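\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dlog}{dlog}

\title{\textsc{Quadratic forms in high powers of the fundamental ideal have no rational parametrization}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Quadratic forms of dimension $n$ in $I^3$ are the torsors of the even Clifford group $\Gamma^+_n$, and Merkurjev conjectured that for large $n$ they cannot be parametrized by independent variables. We prove the analogous statement for $I^d$, for every sufficiently large $d$ and a suitable $n$, in characteristic $0$. In fact, we construct an $n$-dimensional form in $I^d$ that no chain of rational curves of such forms joins to an isotropic form, even after a field extension of odd degree.
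\end{abstract}

\section{Introduction}

Smirnov and Vishik proposed in \cite{SV} to attack the classification of quadratic forms through the motivic geometry of classifying spaces. The first powers of the fundamental ideal $I$ of the Witt ring fit well in this picture. For even $n$, the $n$-dimensional forms in $I$, $I^2$ and $I^3$ are the torsors of $O_n$, of $SO_n$ and of the even Clifford group $\Gamma^+_n$. The motivic cohomology of the corresponding Nisnevich classifying spaces was computed in \cite{SV} and by Tanania in \cite{T}. This paper is about what happens further down the filtration.

The most basic form of the classification problem asks whether the set $I^d_n(K)$ of isometry classes of $n$-dimensional forms in $I^d(K)$ can be described by free parameters. Fix an algebraically closed field $k$ of characteristic $0$. A \emph{rational family} in $I^d_n$ is a non-degenerate quadratic form of rank $n$, over a non-empty open subset of an affine space over $k$, whose generic fiber lies in $I^d$. Its \emph{members} over a field $K\supset k$ are its fibers at $K$-points.

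For $d=1$ and $d=2$, the families $\la x_1,\dots,x_n\ra$ and $\la x_1,\dots,x_{n-1},x_1\cdots x_{n-1}\ra$ contain all forms. For $d=3$, such families come from the theorems of Pfister \cite{P} if $n\le 12$ and of Rost \cite{R} if $n=14$. Merkurjev conjectured that this stops there, in the precise sense that the classifying space of $Spin_n$, which is stably birational to that of $\Gamma^+_n$, is not retract rational for $n\ge 15$ (see \cite{M1,M2}). By \cite{BRV} and \cite{CM}, the number of parameters needed for $I^3_n$ grows exponentially with $n$, but this does not tell whether they can be chosen independent. To our knowledge, no form in any $I^d_n$ has been shown to lie outside all rational families. We construct such forms, and the obstruction is $R$-equivalence (see Definition \ref{Req}).

\begin{thm}\label{intro}
For every sufficiently large $d$, there are an integer $n$, an abelian variety $A$ over $k$ and a form $q\in I^d_n(k(A))$ such that:

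1) for any extension $K/k(A)$ of odd degree, all the forms that are $R$-equivalent to $q_K$ in $I^d_n(K)$ are anisotropic;

2) for any such $K$, the form $q_K$ is not a member of any rational family in $I^d_n$;

3) the set $I^d_n(k(A))$ has infinitely many $R$-equivalence classes.
\end{thm}

Thus, no classification in the style of Pfister and Rost exists for these $d$ and $n$, even if one allows infinitely many families and extensions of odd degree. It also follows that forms in $I^d_n$ need not lift to regular local rings, and that no algebraic group with retract rational classifying space can play for $I^d_n$ the role that $SO_n$ plays for $I^2_n$ (Corollary \ref{groups}).

The bound on the dimension is essential, since $I^d$ is generated by Pfister forms and so every form joins a rational family after adding enough hyperbolic planes. The assumption on the characteristic provides a valuation with residue characteristic $2$. Our method needs $d$ to be very large, and it leaves open the case $d=4$ as well as Merkurjev's conjecture itself.

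The proof attaches to a form $\la a_1,\dots,a_n\ra$ over a valued field the tensor $\sum a_i\otimes a_i^{-1}$ in $\kappa\otimes_{\kappa^2}\kappa$, where $\kappa$ is the residue field. This combines Knebusch's specialization \cite{Kn} with an invariant of bilinear forms in characteristic $2$ that goes back to Milnor \cite{Mi} and Kato \cite{Ka}. We build $q$ so that its tensor has no deformations other than scalings and infinitesimal automorphisms of $\kappa$. A rational curve through $q$ then produces a rational curve on the reduction of $A$, which is constant.

Several ingredients have precedents. The building blocks of $q$ are Reed--Muller words. Their relation with $I^d$ is developed by Huang, Ofek and Reichstein in \cite{HOR}, following \cite{PST}. The forms considered there have monomial entries, so they do lie in rational families. We prevent the variables from moving by gluing many words along Steinberg relations. Encoding a variety in such relations is an idea close to Mn\"ev's universality theorem \cite{Mn} and to the reconstruction of fields from $K_2$ in \cite{BT}. Obstructing rational curves by reduction to positive characteristic is due to Koll\'ar \cite{Ko}, and differential forms were recently applied to classifying spaces of infinitesimal group schemes by Erol and Valloni \cite{EV}.\\

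\textbf{Outline.} Section 2 introduces the tensor invariant and reduces the problem to characteristic $2$. Section 3 produces Reed--Muller words with a strong rigidity property. In Section 4, we glue them into the form $q$, and in Section 5 we determine the first order deformations of its tensor. Section 6 passes from first order deformations to rational curves and proves Theorem \ref{intro}.

\section{Notations and preliminaries}

The following notations are used throughout.

\begin{center}
\begin{tabular}{c|l}
$k$ & algebraically closed field of characteristic $0$\\
$v$ & a valuation on $k$ extending the $2$-adic valuation of $\mathbb{Q}$\\
$\Gamma$, $k_0$ & its value group (divisible) and residue field (algebraically closed)\\
$\kappa$ & a finitely generated extension of $k_0$\\
$L$, $\Omega$ & the subfield $\kappa^2$ and the space of differentials $\Omega^1_{\kappa/L}$\\
$\mathcal R$, $\m$ & the ring $\kappa\otimes_L\kappa$ and the kernel of its multiplication map to $\kappa$\\
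$U(a)$ & the unit $a\otimes a^{-1}$ of $\mathcal R$\\
$\Delta w$ & the element $w\otimes 1+1\otimes w$ of $\m$\\
$a\wedge b$ & the element $a\otimes b+b\otimes a$ of $\mathcal R$, for $a,b\in\kappa$
\end{tabular}
\end{center}

The map $U$ is multiplicative and trivial on $L^\times$. For any derivation $\xi$ of $\kappa$, we have
\begin{equation}\label{formulas}
U(a)\Delta w=a^{-2}\,a\wedge aw,\qquad (\xi\otimes1+1\otimes\xi)\,U(a)=U(a)\Delta(\xi a/a).
\end{equation}

Let $V$ be a finite $\F$-vector space. We identify the group algebra $L[V]$ with the space of functions $V\to L$, and we write $J$ for its augmentation ideal. The degree of a function is its degree as a square-free polynomial.

\begin{prop}\label{RM}
The ideal $J^i$ consists of the functions of degree at most $\dim V-i$. The support of a non-zero element of $J^i$ has at least $2^i$ points.
\end{prop}
\begin{proof}
Over $\F$, these are Berman's theorem \cite{B} and the minimum distance of Reed--Muller codes (see \cite[Section 2]{HOR}). The statements extend to $L$ by linearity.
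\end{proof}

If $V'\subset V$ is a subspace, a projection onto $V'$ shows that $J^i\cap L[V']$ is the $i$th power of the augmentation ideal of $L[V']$.

Let $(a_\nu)_{\nu\in B}$ be a $2$-basis of $\kappa$, so that the square-free monomials $a^\alpha$, with $\alpha\in\F^B$, form a basis of $\kappa$ over $L$. The map $\alpha\mapsto U(a^\alpha)$ embeds $L[\F^B]$ in $\mathcal R$, and
$$\mathcal R=\bigoplus_{\psi\in\F^B}(1\otimes a^\psi)\,L[\F^B],\qquad \m^i=\bigoplus_{\psi\in\F^B}(1\otimes a^\psi)\,J^i.$$
So, an element of $\mathcal R$ has a \emph{$\psi$-component} for each $\psi$, which is a function on $\F^B$. Up to a factor in $L^\times$, its value at $\alpha$ is the coefficient of $a^\alpha\otimes a^{\alpha+\psi}$. The graded ring $\bigoplus\m^i/\m^{i+1}$ is the exterior algebra of $\Omega$, with $1+U(a)$ corresponding to $\dlog a$.

For $S\subset B$, set $\theta_S=\prod_{\nu\in S}a_\nu\,\partial/\partial a_\nu$. This operator fixes $a^\alpha$ if $S$ is contained in the support of $\alpha$, and kills it otherwise. Since it is a product of derivations,
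\begin{equation}\label{order}
(\theta_S\otimes\theta_{S'})\,\m^i\subset\m^{i-|S|-|S'|}.
\end{equation}

Now, let $K\supset k$ be a field with an extension of $v$ that has value group $\Gamma$ and residue field $\kappa$. Any $a\in K^\times$ is a unit times an element of $k^\times$, and we define $U(a)$ by applying $U$ to the residue of this unit. This is well defined because $k_0\subset L$.

\begin{prop}\label{spec}
There is a ring homomorphism $\beta:W(K)\to\mathcal R$ with $\beta\la a\ra=U(a)$. It maps $I^d(K)$ to $\m^d$.
\end{prop}
\begin{proof}
The ring $W(K)$ is the quotient of $\mathbb{Z}[K^\times/K^{\times2}]$ by $1+\la-1\ra$ and by the elements $(1-\la a\ra)(1-\la 1-a\ra)$. The first one clearly maps to $0$. If $v(a)>0$ or $v(1-a)>0$, then one factor of the second maps to $0$. If $v(a)<0$, then $U(a)=U(1-a)$ and $(1+U(a))^2=0$. If $a$ and $1-a$ are units, both factors map to multiples of $\Delta\bar a$, whose square is $0$. Finally, $1+U(a)\in\m$.
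\end{proof}

The same proof works for a valued field with residue field $\kappa(t)$, with $\mathcal R$ replaced by
$$\mathcal R(t)=\mathcal R\otimes_LL(t)=\kappa(t)\otimes_{L(t)}\kappa(t).$$
Here $U(t)=1$, so every $U(f)$ is regular at $t=0$ and $t=\infty$. For a polynomial $f$, its values there are obtained by applying $U$ to the lowest and to the highest non-zero coefficient.

\begin{dfn}\label{Req}
Two forms $q_0,q_1\in I^d_n(K)$ are \emph{linked} if there are $f_1,\dots,f_n\in K[t]$, non-zero at $0$ and $1$, such that $\la f_1,\dots,f_n\ra\in I^d(K(t))$ and $q_i\cong\la f_1(i),\dots,f_n(i)\ra$ for $i=0,1$. We call \emph{$R$-equivalence} the equivalence relation generated in this way.
\end{dfn}

\begin{dfn}
An element $\beta\in\mathcal R$ is \emph{isolated}, for given $d$ and $n$, if the following holds. Whenever $f_1,\dots,f_n\in\kappa(t)^\times$ are such that $\beta_t=\sum U(f_\nu)$ lies in $\m^d\mathcal R(t)$ and has value $\beta$ at $t=0$, we have $\beta_t\in U(\kappa(t)^\times)\beta$.
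\end{dfn}

\begin{prop}\label{reduction}
Let $q\in I^d_n(K)$ and suppose that $\beta=\beta(q)$ is isolated. If $q'$ is $R$-equivalent to $q$, then $\beta(q')\in U(\kappa^\times)\beta$.
\end{prop}
\begin{proof}
Let $f_1,\dots,f_n$ link $q_0$ and $q_1$. For $\omega\ge0$ in $\Gamma$, consider the valuation on $K(t)$ given by $\sum b_it^i\mapsto\min(v(b_i)+i\omega)$. Its residue field is $\kappa(z)$, where $z$ is the residue of $t/b$ for some $b\in k$ of value $\omega$. Let $\beta_\omega\in\m^d\mathcal R(z)$ be the image of $\la f_1,\dots,f_n\ra$, and call $\omega$ good if $\beta_\omega\in U(\kappa(z)^\times)\beta$. Since $\beta$ is isolated, $\omega$ is good if and only if $\beta_\omega(0)\in U(\kappa^\times)\beta$, and also if and only if $\beta_\omega(\infty)\in U(\kappa^\times)\beta$.

Choose $\omega_1>\dots>\omega_m=0$ so that $\omega_2,\dots,\omega_m$ include all $\omega\ge0$ at which the minimum above is attained twice for some $f_\nu$. At $\omega_1$, the constant terms dominate, so $\beta_{\omega_1}(0)=\beta(q_0)$. The highest dominant term of $f_\nu$ at $\omega_i$ is its lowest dominant term at $\omega_{i+1}$, so $\beta_{\omega_i}(\infty)=\beta_{\omega_{i+1}}(0)$. Hence, $\beta(q_0)\in U(\kappa^\times)\beta$ if and only if $0$ is good. The last condition is invariant under $t\mapsto1-t$, so it is also equivalent to $\beta(q_1)\in U(\kappa^\times)\beta$.
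\end{proof}

\section{Rigid Reed--Muller words}

Let $s$ be the least positive integer with $12s^2-d\ge s^{3/2}$, and set
$$r=12s,\qquad N=sr=12s^2,\qquad c=N-d.$$
From now on $d$, and hence $s$, is sufficiently large. Then, $s^{3/2}\le c\le2s^{3/2}$. All constants implied by $O(\cdot)$ are absolute.

We call a set \emph{thin} if it has $2^{O(s\log s)}$ elements. Proposition \ref{RM} gives the following principle.
\begin{quote}
$(\ast)$ An element of $J^{d-6}$ with thin support is zero. So is a function with thin support and degree at most $3c$ on an affine space of dimension at least $N-4$.
\end{quote}

\begin{lem}\label{hyper}
For any integer $M$ between $2^c$ and $2^{c+1}$, there is a family $\mathcal H$ of $M$ subsets of $\{1,\dots,N\}$ of size $c$, called edges, such that:

(H1) two different edges have at most $c/10$ common vertices;

(H2) for any vertex $\nu$ and any set $Y$ with $|Y|\le5c$, some edge $E\ni\nu$ satisfies $E\cap Y\subset\{\nu\}$;

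(H3) different vertices lie on different numbers of edges.
\end{lem}
\begin{proof}
Choose the edges independently and uniformly. A given pair violates (H1) with probability at most $2^c(c/N)^{c/10}$, which is $o(M^{-2})$ because $c/N\to0$. Given $\nu$ and $Y$, one edge is as in (H2) with probability at least $(c/N)(1-6c/N)^c\ge2^{-O(s)}$. So, (H2) fails with probability at most $N2^N\exp(-2^{c-O(s)})$. Finally, the difference of the degrees of two vertices is a sum of $M$ independent symmetric variables with values in $\{0,\pm1\}$, each non-zero with probability at least $c/N$. It vanishes with probability $O((Mc/N)^{-1/2})=o(N^{-2})$.
\end{proof}

Let $\Lambda=\F[X_1,\dots,X_N]/(X_1^2,\dots,X_N^2)$, which is the graded ring of the degree filtration on functions $\F^N\to\F$. Write $X_P=\prod_{\nu\in P}X_\nu$ and
$$F=\sum_{E\in\mathcal H}X_E.$$
Fix for a moment a set of vertices $\psi$ and a vertex $\nu\in\psi$. A \emph{ridge} is a set that avoids $\nu$ and has the form $E\setminus\{\nu'\}$, with $E$ an edge and $\nu'\in E\cap\psi$. Let $F_0$ be the sum of the $X_E$ with $\nu\notin E$, and $H_0$ the sum of the $X_Y$ over all ridges $Y$.

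\begin{lem}\label{ann}
Let $G\in\Lambda$ be homogeneous.

1) If $\deg G\le c+1$ and $GF=0$, then $G\in(F)$.

2) If $\deg G\le c$, $G$ does not involve $X_\nu$ and $GF_0H_0=0$, then $G\in(F_0,H_0)$.
\end{lem}
\begin{proof}
For a set $P$ of size $\deg G$, write $G[P]$ for the coefficient of $X_P$. By (H1), at most one edge has $0.7c$ or more vertices in $P$. Call it $E_P$, and put $E_P=\emptyset$ if there is none. All the auxiliary edges below exist by (H2).

1) Let $E'$ be an edge disjoint from $P\cup E_P$. By (H1), the only edges inside $P\cup E'$ are $E'$ and possibly $E_P\subset P$. Look at the coefficient of $X_{P\cup E'}$ in $GF$. It shows that $G[P]=0$ if $P$ contains no edge, and that $G[P]=G[E'\cup Q]$ if $P=E_P\sqcup Q$ with $E_P$ an edge. Any two edges avoiding $Q$ are disjoint from a third one avoiding $Q$. So, $G[E\sqcup Q]$ depends only on $Q$, and $G\in(F)$.

2) Let $\nu\notin P$. Choose edges $E'\not\ni\nu$ and $E''\ni\nu$ such that $P\cup E_P$, $E'$ and $Y''=E''\setminus\{\nu\}$ are pairwise disjoint. An edge with at least $c-1$ vertices in $P\cup E'\cup Y''$ is $E'$, $E''$ or $E_P$. Therefore, the coefficient of $X_{P\cup E'\cup Y''}$ in $GF_0H_0$ gives
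\begin{equation}\label{coef}
G[P]=\sum_{Y\subset P}G[(P\setminus Y)\cup Y'']+\epsilon_P\Big(G[E']+\sum_{Y\subset E'}G[(E'\setminus Y)\cup Y'']\Big),
\end{equation}
where $Y$ runs over ridges, and $\epsilon_P$ is $1$ if $P$ is an edge and $0$ otherwise.

If $P=Q\sqcup(E\setminus\{\nu\})$ with $E\ni\nu$, then (\ref{coef}) reads $G[P]=G[Q\cup Y'']$. As before, it follows that $G[P]$ depends only on $Q$. After subtracting a multiple of $H_0$, which is allowed since $H_0^2=0$, all these coefficients vanish. Then, (\ref{coef}) becomes $G[P]=\epsilon_PG[E']$, so $G$ is a multiple of $F_0$.
\end{proof}

For $\psi\in\F^N$, let $\tau_\psi$ be the translation by $\psi$ on functions.

\begin{prop}\label{null}
Let $f:\F^N\to\F$ have degree $c$ and leading form $F$, and let $g:\F^N\to L$.

1) If $\deg g\le c+1$ and $g(f+1)=0$, then $g=\ell f$ for an affine function $\ell$.

2) If $\psi\neq0$, $\deg g\le c$, $\tau_\psi g=g$ and $g(f+1)(\tau_\psi f+1)=0$, then $g=\ell f+\tau_\psi(\ell f)$ for an affine function $\ell$.
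\end{prop}
\begin{proof}
By linearity, we may assume that $g$ has values in $\F$. In 1), the leading form of $g$ kills $F$. By Lemma \ref{ann}, we can lower the degree of $g$ by subtracting some $\ell f$, and we conclude by induction.

In 2), identify $\psi$ with its support, pick $\nu\in\psi$ and put $h=f+\tau_\psi f$. Then, $g(f+1)(h+1)=0$. On the hyperplane $X_\nu=0$, the functions $f$ and $h$ have leading forms $F_0$ and $H_0$. The same induction gives $g=\epsilon f+\ell_0h$ on this hyperplane, with $\epsilon$ constant and $\ell_0$ affine. Let $\ell$ be the affine function that equals $\ell_0+\epsilon$ on the hyperplane and satisfies $\tau_\psi\ell=\ell+\epsilon$. Then, $g$ and $\ell f+\tau_\psi(\ell f)$ agree on the hyperplane and are both $\tau_\psi$-invariant, so they are equal.
\end{proof}

Divide the $N$ coordinates into $s$ classes of size $r$. A \emph{transversal pair} is a set of two coordinates from different classes.

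\begin{lem}\label{glue}
Let $b,b'\in\F^N$, $c'\le c+1$ and $g:\F^N\to L$. Suppose that, for all disjoint transversal pairs $S$ and $S'$, the function $g$ has degree at most $c'$ on the flat of points that agree with $b$ on $S$ and with $b'$ on $S'$. Then, $g$ agrees outside a thin set with a function of degree at most $c'$.
\end{lem}
\begin{proof}
First, suppose that $g$ has degree at most $c'$ on each flat of points that agree with $b$ on a single transversal pair. After a translation, $b=0$. Then, a monomial of $g$ of degree greater than $c'$ meets every transversal pair, so it contains all the variables outside one class. These monomials are supported on a common set of at most $s2^r$ points, and deleting them proves this simpler statement.

In general, apply it on each flat $Y_{S'}$ of points that agree with $b'$ on $S'$, using the coordinates outside $S'$. We get functions $g_{S'}$ of degree at most $c'$ on $Y_{S'}$, each agreeing with $g$ outside a thin set. By $(\ast)$, they agree on overlaps. Hence, after changing $g$ on a thin set, it has degree at most $c'$ on every $Y_{S'}$. Now, apply the simpler statement to $b'$.
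\end{proof}

\section{Construction of the form}

Let $C$ be the elliptic curve $y(1-y)=x^3$, which has good reduction at $2$, and let $Z=C\times C$, with coordinates $x,y,x',y'$. The variety $A$ will be a power of $Z$. Good reduction extends $v$ to $k(A)$, with value group $\Gamma$ and residue field $k_0(A)$.

Let $K/k(A)$ be an extension of odd degree. Some extension of $v$ to $K$ has odd local degree. Its value group is $\Gamma$, and its residue field $\kappa$ has odd degree over $k_0(A)$, so it is separable. In particular, any $2$-basis of $k_0(A)$ is a $2$-basis of $\kappa$. We keep these $K$ and $\kappa$ for the rest of the paper, and we denote a unit and its residue by the same symbol.

Our first step is to encode $Z$ in Steinberg relations. Consider the pairs
$$(a,b)=(x',x),\quad(x'x,x),\quad(x'x^2,x),\quad(x',y),\quad(x'y,1-y),$$
together with the five pairs obtained by exchanging the two factors of $Z$. Each of them reduces to a $2$-basis of $k_0(Z)$.

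\begin{dfn}
The \emph{letters} are the following elements of $k(Z)$, where $(a,b)$ runs over these ten pairs:
$$a,\quad b,\quad ab,\quad1-a,\quad1-b,\quad1-ab,\quad a(1-b),\quad z=\frac{1-a}{1-ab},\quad1-z=\frac{a(1-b)}{1-ab}.$$
A \emph{frame} is an ordered pair of letters that reduces to a $2$-basis of $k_0(Z)$. The \emph{standard frame} is $(x,x')$.
\end{dfn}

Taking differentials, we see that $(a,1-b)$, $(z,1-ab)$ and $(1-z,1-ab)$ are frames, and that every letter belongs to a frame.

\begin{lem}\label{letters}
Embed $k_0(Z)$ in $\kappa$ by one of the projections $A\to Z$. Let $w$ be a function from the letters to $\kappa/L$ such that:

(a) $w(ab)=w(a)+w(b)$ if $(a,b)$ is a frame and $ab$ is a letter;

(b) $u\,w(u)+(1+u)\,w(1-u)\in L+Lu$ if $u$ and $1-u$ are letters.

\noindent Then, there is a derivation $\xi:k_0(Z)\to\kappa$ such that $w(u)=\xi u/u$ for all letters $u$.
\end{lem}
\begin{proof}
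If $u$ and $1-u$ are letters, then $u$ and $1+u$ form a basis of $L+Lu$. By (b), there is a unique $D(u)\in\kappa$ such that $D(u)/u$ represents $w(u)$ and $D(u)/(1+u)$ represents $w(1-u)$. We have $D(u)=D(1-u)$. Any derivation $\xi$ gives a solution of (a) and (b) with $D=\xi$, and we may subtract it from $w$.

We claim that, for each of the ten pairs,
\begin{equation}\label{leibniz}
D(ab)/ab=D(a)/a+D(b)/b.
\end{equation}
After subtracting a derivation, $D(a)=D(b)=0$. Then, $w$ vanishes at $a$, $b$, $1-a$, $1-b$, $ab$ and $a(1-b)$. So, $D(ab)=e\,ab$ with $e\in L$, and $\eta=e\,ab/(1+ab)$ represents $w(1-ab)$. By (a), it also represents $w(z)$ and $w(1-z)$. Condition (b) at $z$ now says that $\eta\in L+Lz$. Since $dz$ and $d(ab)$ are independent, $e=0$, which proves the claim.

Now, subtract a derivation so that $D(x)=D(x')=0$. By (\ref{leibniz}), $D(x'x^i)=0$ for $i\le3$. Since $x'x^3=x'y(1-y)$, it also gives $D(y)/y+D(y)/(1+y)=0$. Hence, $D(y)=D(x'y)=0$. By symmetry, $D$ vanishes at $a$, $b$ and $ab$ for all ten pairs. Using (a), we obtain $w=0$.
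\end{proof}

Next, we work on $Z^{6s}$. Its factors are called \emph{blocks}, and we divide them into six \emph{sectors} of $s$ blocks each. We give each block two of the coordinates of $\F^r$, and write $V_\mu$ and $V_\gamma$ for the subspaces belonging to a block $\mu$ and to a sector $\gamma$.

\begin{dfn}
A \emph{chart} $i$ consists of a block, called its \emph{special block}, and a frame. It defines a list of $r$ functions on $Z^{6s}$, by taking this frame in the special block and the standard frame in all the others. For $\alpha\in\F^r$, let $a_i^\alpha$ be the corresponding monomial in this list, and let $x^\alpha$ be the monomial in the standard frames.

A \emph{relation} $\rho$ consists of a block $\mu$ and a set of two or three pairs $(i,\alpha)$, with $i$ a chart and $\alpha\in V_\mu$, whose values $a_i^\alpha\in k(Z)$ are of the form $u,u$ or $1,u,1-u$, respectively. A sector is \emph{free} for $\rho$ if it contains neither $\mu$ nor the special block of any chart occurring in $\rho$.
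\end{dfn}

The number $p$ of charts is $O(s)$, and there are $O(s^4)$ relations. Each relation has at least two free sectors.

\begin{lem}\label{markers}
One can choose, for each relation $\rho$ and each free sector $\gamma$, a set $M_{\rho,\gamma}$ of $s^3$ vectors in $V_\gamma$, called markers of $\rho$, such that:

(M1) any non-zero affine function on $V_\gamma$ is non-zero at $s^3/4$ or more elements of $M_{\rho,\gamma}$;

(M2) all markers are distinct, and any sum of one, two, three or four different markers is non-zero in at least three blocks.
\end{lem}
\begin{proof}
Choose the markers independently and uniformly. For a given $\F$-valued function, (M1) fails with probability at most $\exp(-s^3/8)$ by Hoeffding's inequality, and there are $2^{O(s)}$ cases. A given sum violates (M2) with probability at most $s^24^{2-s}$, and the number of sums is polynomial in $s$.
\end{proof}

By composing with linear forms, we may use (M1), and (F3) below, for affine functions with values in any $\F$-vector space. For a chart $i$, set
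$$\mathcal S_i=\{\alpha+m:\ (i,\alpha)\text{ occurs in a relation }\rho\text{ and }m\text{ is a marker of }\rho\}\subset\F^r.$$
By (M2), an element $\alpha+m$ of $\mathcal S_i$ is non-zero and determines $m$, $\rho$ and $\alpha$. Since markers lie in free sectors, $a_i^{\alpha+m}=a_i^\alpha x^m$.

Now, consider the grid $\{1,\dots,s\}^p$, whose directions are indexed by the charts. We call its points \emph{nodes}, and by a \emph{line} we mean an axis-parallel line. So, a line has $s$ nodes, a node lies on one line for each chart, and two lines share at most one node. The numbers of nodes and lines are $2^{O(s\log s)}$.

Let $A$ be the product of one copy of $Z^{6s}$ for each node. For a node $h$, let $V_h$ be its copy of $\F^r$, and let $\kappa_h\subset\kappa$ be the field generated over $L$ by the functions on its factor of $A$. For a line $j$, let $V_j=\bigoplus_{h\in j}V_h\cong\F^N$, and let $\kappa_j$ be the compositum of the $\kappa_h$ with $h\in j$.

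If $j$ has direction $i$, we use the chart $i$ at each node of $j$ to get $N$ functions $a_{j,1},\dots,a_{j,N}$ on $A$. Their monomials $a_j^\chi$, with $\chi\in V_j$, form a basis of $\kappa_j$ over $L$. Adding the standard frames at the nodes outside $j$, we get a $2$-basis of $\kappa$, which we call the \emph{$j$-basis}. The standard frames at all nodes form the \emph{standard basis}.

By Lemma \ref{hyper}, we can choose for each line $j$ a family $\mathcal H_j$, in such a way that different lines have different numbers of edges. Let $F_j=\sum_{E\in\mathcal H_j}X_E$.

\begin{lem}\label{words}
For each line $j$, of direction $i$, there is a function $f_j:V_j\to\F$ such that:

(F1) $f_j$ has degree $c$ and leading form $F_j$;

(F2) for each $h\in j$, the restriction of $f_j$ to $V_h$ is the indicator function of $\mathcal S_i$;

(F3) for each $h\in j$, each $\psi\in V_j\setminus V_h$, each set of markers $M_{\rho,\gamma}\subset V_h$ and each non-zero affine function $g$ on $V_\gamma$, at least two $m\in M_{\rho,\gamma}$ satisfy $g(m)\ne0$ and $f_j(\psi+m)=0$.
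\end{lem}
\begin{proof}
Add to $F_j$ the pull-backs of the indicator function of $\mathcal S_i$ under the projections $V_j\to V_h$. Then, add a uniformly random combination of the monomials of degree at most $r+1$ that involve at least two nodes. Since $r+1<c$ and $0\notin\mathcal S_i$, we get (F1) and (F2).

In (F3), let $\nu$ be a non-zero coordinate of $\psi$ outside $h$. The random coefficients of the monomials $X_\nu X_P$, with $P$ a non-empty set of coordinates at $h$, make the values $f_j(\psi+m)$ independent and uniform, after omitting at most one $m$. By (M1), a given instance of (F3) fails with probability at most $s^32^{1-s^3/4}$. There are only $2^{O(s^2)}$ instances.
\end{proof}

Let $\Sigma_j\subset V_j$ be the support of $f_j$. A point of $\Sigma_j$ is \emph{small} if it lies in some $V_h$, and \emph{big} otherwise.

\begin{dfn}
Let $q=\la a_1,\dots,a_n\ra$ be the diagonal form over $k(A)$ with the following entries:

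-- the element $a_j^\chi$, for each line $j$ and each big point $\chi\in\Sigma_j$;

-- the element $x^mu(1-u)$ at the node $h$, for each $h$ and each marker $m$ of a relation with values $1,u,1-u$.
\end{dfn}

\begin{prop}\label{inId}
In the Witt ring of $k(A)$, we have $q=\sum_j\sum_{\chi\in\Sigma_j}\la a_j^\chi\ra$, and this class lies in $I^d$.
\end{prop}
\begin{proof}
Group the small points of all lines by node and marker. By (F2), a group contributes either $\la x^m\ra\la u,u\ra=0$ or $\la x^m\ra\la1,u,1-u\ra=\la x^mu(1-u)\ra$, since $-1$ is a square. This proves the formula. The ring homomorphism $\F[V_j]\to W(k(A))$ given by $\chi\mapsto\la a_j^\chi\ra$ maps $J$ to $I$, and $f_j\in J^d$ by Proposition \ref{RM}.
\end{proof}

From now on, we write
\begin{equation}\label{beta}
\beta=\beta(q_K)=\sum_{\nu=1}^nU(a_\nu)=\sum_j\sum_{\chi\in\Sigma_j}U(a_j^\chi)\in\m^d.
\end{equation}
Let $W\subset\kappa$ be the $L$-span of $a_1,\dots,a_n$, and let $W^+$ be the $L$-span of all the $a_j^\chi$ with $\chi\in\Sigma_j$. For a relation $\rho$ at a given node, let $W_\rho$ be the $L$-span of its values, which is $Lu$ or $L+Lu$. Since $u(1+u)\in L+Lu$, we have $W\subset W^+$.

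\begin{lem}\label{direct}
The space $W^+$ is the direct sum of the spaces $La_j^\chi$, for $\chi$ big, and of the spaces $x^mW_\rho$, for all nodes and markers. In particular, $a_1,\dots,a_n$ are independent over $L$, and the tensor $\beta$ has rank $n$.
\end{lem}
\begin{proof}
In the $j$-basis, a big monomial $a_j^\chi$ involves two nodes of $j$, so it does not occur in any element of $\kappa_l$ with $l\ne j$. This separates the big points. In the standard basis, $x^mW_\rho$ involves only exponents in $m+V_\mu$, where $\mu$ is the block of $\rho$. By (M2), these sets are disjoint and do not contain $0$.
\end{proof}

\section{First order deformations}

The aim of this section is the following result.

\begin{thm}\label{first}
Let $w_1,\dots,w_n\in\kappa$ be such that $\delta=\sum U(a_\nu)\Delta w_\nu$ lies in $\m^d$. Then, there are $\lambda\in\kappa$ and a derivation $\xi$ of $\kappa$ such that
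$$\delta=(\Delta\lambda)\,\beta+(\xi\otimes1+1\otimes\xi)\,\beta.$$
\end{thm}

Write $\delta=\delta_0+\sum_j\delta_j$, where $\delta_j=\sum_\chi U(a_j^\chi)\Delta w_\chi$ collects the big points of $\Sigma_j$, and $\delta_0$ collects the remaining entries of $q$. By (\ref{formulas}), we have $\delta_j\in\kappa_j\wedge\kappa$ and $\delta_0\in\sum_h\kappa_h\wedge\kappa$.

For an affine map $\ell:V_j\to\kappa$, set
$$\delta_j(\ell)=\sum_{\chi\in\Sigma_j}U(a_j^\chi)\,\Delta\ell(\chi).$$
This lies in $\m^d$, because $f_j$ and the functions $X_\nu f_j$ lie in $J^{d-1}$, and $\Delta$ has values in $\m$.

\begin{lem}\label{step1}
For each line $j$, there is an affine map $\ell_j:V_j\to\kappa$ such that all the components of $\varepsilon_j=\delta_j+\delta_j(\ell_j)$ in the $j$-basis have thin support.
\end{lem}
\begin{proof}
Expand $w_\chi=\sum_\psi w_\psi(\chi)a^\psi$ in the $j$-basis, and extend the $L$-valued functions $w_\psi$ by zero outside the big points of $\Sigma_j$. The $\psi$-component of $\delta_j$ is $w_\psi+\tau_\psi w_\psi$. If $\ell=\sum_\psi\ell_\psi a^\psi$, the $\psi$-component of $\delta_j(\ell)$ is $\ell_\psi f_j+\tau_\psi(\ell_\psi f_j)$, where $\ell_\psi f_j$ is extended by zero outside $V_j$. So, we can choose each $\ell_\psi$ separately, and we take $\ell_0=0$.

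Let $S$ and $S'$ be disjoint transversal pairs of coordinates of $V_j$, the classes being the nodes. Both $\theta_S$ and $\theta_{S'}$ kill $\kappa_l$ for $l\ne j$, as well as every $\kappa_h$. By (\ref{order}),
$$(\theta_S\otimes\theta_{S'})\,\delta_j=(\theta_S\otimes\theta_{S'})\,\delta\in\m^{d-4}.$$
On $V_j$, this operator multiplies the $\psi$-component by the indicator function of a flat $Y$ of codimension $4$. The flat $Y$ consists of the points $\chi$ such that $\chi$ equals $1$ on $S$ and $\chi+\psi$ equals $1$ on $S'$.

Suppose that $\psi\notin V_j$. The $\psi$-component is then supported on the space $V_j+\F\psi$, of dimension $N+1$, and it equals $w_\psi$ on $V_j$. By Proposition \ref{RM}, $w_\psi1_Y$ has degree at most $c+5$, so $w_\psi$ has degree at most $c+1$ on $Y$. By Lemma \ref{glue}, $w_\psi$ agrees outside a thin set with a function $g$ of degree at most $c+1$ on $V_j$. Since $w_\psi(f_j+1)=0$, we get $g(f_j+1)=0$ by $(\ast)$. Proposition \ref{null} gives $g=\ell_\psi f_j$.

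Suppose that $0\ne\psi\in V_j$. In the same way, $w_\psi+\tau_\psi w_\psi$ has degree at most $c$ on each $Y$, so it agrees outside a thin set with a function $g$ of degree at most $c$. By $(\ast)$, we have $\tau_\psi g=g$ and $g(f_j+1)(\tau_\psi f_j+1)=0$. Proposition \ref{null} gives $g=\ell_\psi f_j+\tau_\psi(\ell_\psi f_j)$.
\end{proof}

\begin{lem}\label{step2}
We have $\delta=\sum_j\delta_j(\ell_j)$.
\end{lem}
\begin{proof}
The difference of the two sides is $\varepsilon=\delta_0+\sum_j\varepsilon_j$, and it lies in $\m^d$. Let $a^\alpha\otimes a^{\alpha'}$ be a monomial occurring in $\varepsilon_j$, in the $j$-basis. We claim that $\alpha$ or $\alpha'$ lies in $V_l$ for some $l\ne j$.

Suppose not. Since two nodes lie on at most one line, the supports of $\alpha$ and $\alpha'$ contain sets $S$ and $S'$ of at most three coordinates, neither of which is contained in a line other than $j$. Then, $\theta_S\otimes\theta_{S'}$ kills $\delta_0$ and all the $\varepsilon_l$ with $l\ne j$. So, $(\theta_S\otimes\theta_{S'})\varepsilon_j\in\m^{d-6}$. Its components have thin support, so it vanishes by $(\ast)$. But the operator fixes our monomial, which is a contradiction.

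Moreover, one of $\alpha$ and $\alpha'$ lies in $V_j$, because $\varepsilon_j\in\kappa_j\wedge\kappa$. Since $V_j\cap V_l$ is contained in some $V_h$, it follows that
$$\varepsilon\in\sum_{j\ne l}\kappa_j\otimes\kappa_l+\sum_h(\kappa_h\otimes\kappa+\kappa\otimes\kappa_h).$$
In the standard basis, each summand on the right contributes at most $2^r$ points to the support of a given component. So, the components of $\varepsilon$ have thin support, and $\varepsilon=0$ by $(\ast)$.
\end{proof}

It remains to compare the maps $\ell_j$ on lines that meet. This is the purpose of the markers. Fix a node $h$. For a chart $i$, write $\ell_i$ for the restriction to $V_h$ of the map attached to the line through $h$ of direction $i$.

\begin{lem}\label{step3}
For any relation $\rho$ at the node $h$, we have $\sum_{(i,\alpha)\in\rho}a_i^\alpha\,\ell_i(\alpha)\in W_\rho$.
\end{lem}
\begin{proof}
Define an affine map $g:V_h\to\kappa$ by $g(m)=\sum_{(i,\alpha)\in\rho}a_i^\alpha\,\ell_i(\alpha+m)$. We have to show that $g(0)\in W_\rho$. First, we prove that
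\begin{equation}\label{tilt}
x^mg(m)\in W^+\quad\text{for every marker $m$ of $\rho$.}
\end{equation}
Both $\delta$ and the terms of $\delta_j(\ell_j)$ at big points lie in $W\wedge\kappa$. So, by Lemma \ref{step2},
$$\sum_j\sum_{\chi\text{ small}}(a_j^\chi)^{-2}\,a_j^\chi\wedge a_j^\chi\ell_j(\chi)\in W\wedge\kappa.$$
Choose an $L$-linear map $\pi:\kappa\to L$ that vanishes on all the summands of Lemma \ref{direct} except $x^mW_\rho$, and sends each value $a_i^\alpha x^m$, with $(i,\alpha)\in\rho$, to its square. This is possible because squaring is additive. For a relation with three terms, $\pi(x^mu+u^2x^m)=0$. Hence, $\pi(W)=0$ in all cases, and applying $\pi\otimes1$ gives (\ref{tilt}).

Choose a $2$-basis of $\kappa$ over $\kappa_h$, by using the chart of $j$ at the other nodes of each line $j$ through $h$, and standard frames elsewhere. Expand $g=\sum_\eta g^\eta a^\eta$, with $g^\eta:V_h\to\kappa_h$ affine. If $h\notin l$, then the elements of $\kappa_l$ have all their coefficients in $L$. We consider (\ref{tilt}) for each $\eta$ separately.

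Suppose that $\eta\ne0$ is supported on a line $j$ through $h$, which is then unique. Choose a free sector $\gamma$ that does not contain the special block of the chart of $j$. Then, $x^m=a_j^m$ for $m\in V_\gamma$. Write $g^\eta=\sum_{\zeta\in V_h}g_\zeta a_j^\zeta$, with $L$-valued affine functions $g_\zeta$. If $m\in M_{\rho,\gamma}$ and $g_\zeta(m)\ne0$, then (\ref{tilt}) implies that $\zeta+m=0$ or $\eta+\zeta+m\in\Sigma_j$. By (F3), $g_\zeta$ vanishes on $V_\gamma$. Hence, $g^\eta(0)=0$.

Suppose that $\eta$ is not supported on a line through $h$. Take any free sector $\gamma$ and write $g^\eta=\sum g_\zeta x^\zeta$. By (\ref{tilt}), $x^mg^\eta(m)\in L$, so $g_\zeta$ is non-zero on at most one element of $M_{\rho,\gamma}$. By (M1), we get again $g^\eta(0)=0$.

Finally, let $\eta=0$. Take any free sector $\gamma$, write $g^0=\sum g_\zeta x^\zeta$, and let $\mu$ be the block of $\rho$. For $m\in M_{\rho,\gamma}$, condition (\ref{tilt}) gives
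\begin{equation}\label{node}
x^mg^0(m)\in L\oplus\bigoplus_{m'}x^{m'}W_{\rho'},
\end{equation}
where $m'$ runs over the markers of all relations $\rho'$. So, if $g_\zeta(m)\ne0$, then $\zeta+m=m'+\alpha'$, where either $m'=\alpha'=0$, or $m'$ is a marker and $\alpha'$ is supported in the block of its relation. Let $\zeta\notin V_\mu$. Then, $m'\ne m$. If $m_1\ne m_2$ are two such markers, then $m_1+m_1'+m_2+m_2'$ is supported in two blocks, and (M2) forces $m_2=m_1'$. Thus, $g_\zeta$ is non-zero on at most two elements of $M_{\rho,\gamma}$, and it vanishes on $V_\gamma$ by (M1).

Therefore, $x^mg^0(m)$ involves only exponents in $m+V_\mu$. By (\ref{node}), we get $g^0(m)\in W_\rho$ for all $m\in M_{\rho,\gamma}$. Applying (M1) to $g^0$ modulo $W_\rho$, we obtain $g(0)=g^0(0)\in W_\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{first}]
Lemma \ref{step3}, applied to the relations with values $1,1$, shows that $\ell_j(0)\equiv\ell_l(0)$ modulo $L$ whenever $j$ and $l$ meet. The grid is connected, so all the $\ell_j(0)$ are congruent to one element $\lambda$. The maps $\ell_j+\lambda:V_j\to\kappa/L$ are then linear.

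Fix a node and a block $\mu$. For a letter $u$, set $w(u)=\ell_i(\alpha)+\lambda\in\kappa/L$, for any chart $i$ and any $\alpha\in V_\mu$ with $a_i^\alpha=u$. By Lemma \ref{step3} for relations with two terms, this does not depend on the choice. Condition (a) of Lemma \ref{letters} holds by linearity, since every frame at $\mu$ is used by some chart. Condition (b) is Lemma \ref{step3} for relations with three terms.

So, we get a derivation for each factor $Z$ of $A$. Together, they define a derivation $k_0(A)\to\kappa$, which extends to a derivation $\xi$ of $\kappa$ by separability. We have
$$\ell_j(\chi)\equiv\lambda+\xi(a_j^\chi)/a_j^\chi\pmod L$$
for all $j$ and $\chi$, because both sides are affine and agree at $0$ and at the basis vectors. Now, the theorem follows from Lemma \ref{step2}, (\ref{formulas}) and (\ref{beta}).
\end{proof}

\section{The $R$-equivalence class of $q$}

By a \emph{formal automorphism} we mean a continuous automorphism of $\kappa[[t]]$ that fixes $k_0$ and $t$ and is the identity modulo $t$. It preserves $L[[t]]$, so it acts on $\mathcal R[[t]]=\kappa[[t]]\otimes_{L[[t]]}\kappa[[t]]$ and preserves $\m^d[[t]]$. For any derivation $\xi$ of $\kappa$ and any $i\ge1$, there is a formal automorphism congruent to $1+t^i\xi$ modulo $t^{i+1}$. Indeed, we can define it on a separating transcendence basis and extend it by Hensel's lemma.

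\begin{prop}\label{formal}
Let $b_1,\dots,b_n\in\kappa[[t]]^\times$ be such that $\beta_t=\sum U(b_\nu)$ lies in $\m^d[[t]]$ and reduces to $\beta$. Then, $\beta_t=U(\lambda)\varphi(\beta)$ for some $\lambda\in\kappa[[t]]^\times$ and some formal automorphism $\varphi$.
\end{prop}
\begin{proof}
Since $\beta$ has rank $n$, the elements $b_\nu(0)$ form a basis of $W$. Endow the free $L[[t]]$-module spanned by the $b_\nu$ with the bilinear form for which they are orthogonal and $(b_\nu,b_\nu)=b_\nu^2$. Then, $(b,b)=b^2$ for every $b$ in this module, and $\beta_t=\sum b_\nu^{-2}\,b_\nu\otimes b_\nu$ is the inverse of the form. So, we may replace the $b_\nu$ by any orthogonal basis without changing $\beta_t$. Modulo $t$, the $a_\nu$ form an orthogonal basis. By Gram--Schmidt, we may assume that $b_\nu\equiv a_\nu$ modulo $t$.

Suppose that $b_\nu\equiv a_\nu(1+t^iw_\nu)$ modulo $t^{i+1}$, with $i\ge1$. The coefficient of $t^i$ in $\beta_t$ is $\sum U(a_\nu)\Delta w_\nu$, and Theorem \ref{first} provides $\lambda$ and $\xi$. Apply to all the $b_\nu$ a formal automorphism congruent to $1+t^i\xi$, and multiply them by $1+t^i\lambda$. By (\ref{formulas}), the new $w_\nu$ satisfy $\sum a_\nu^{-2}\,a_\nu\wedge a_\nu w_\nu=0$. Since the $a_\nu$ are independent, this means that
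$$a_\nu w_\nu=a_\nu^2\sum_{\nu'}c_{\nu\nu'}a_{\nu'}$$
for a symmetric matrix $(c_{\nu\nu'})$ over $L$. The elements $b_\nu+t^ia_\nu^2\sum_{\nu'}c_{\nu\nu'}b_{\nu'}$ are congruent to $a_\nu$ modulo $t^{i+1}$, and by symmetry they are orthogonal modulo $t^{i+1}$. Gram--Schmidt turns them into an orthogonal basis with the same congruences. The successive scalars and automorphisms converge $t$-adically, and the claim follows.
\end{proof}

To show that $\varphi$ is trivial along a rational curve, we recover it from the leading term of $\beta_t$.

\begin{lem}\label{recognize}
Let $B_1,\dots,B_m$ be subsets of a basis of a vector space over an algebraically closed field. Suppose that each has at least $b$ elements and that any two share at most $b-2$. Then, their spans $\la B_i\ra$ are exactly the maximal subspaces $P$ of dimension at least $b$ with $\Lambda^bP\subset\sum_i\Lambda^b\la B_i\ra$.
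\end{lem}
\begin{proof}
Consider a non-zero decomposable vector in the sum. The index sets of its non-zero Pl\"ucker coordinates are connected by exchanges of one element. Each of them lies in some $B_i$, and an exchange cannot change $i$. So, the vector lies in a single $\Lambda^b\la B_i\ra$. We conclude by the irreducibility of the Grassmannian of $b$-planes in $P$.
\end{proof}

Let $\varphi$ be a formal automorphism, $\Bbbk$ an algebraic closure of $\kappa((t))$ and $T=\Omega\otimes_\kappa\Bbbk$. Differentials are taken with $t$ constant. The function $X_E$ on $V_j$ corresponds in $\mathcal R$ to a unit $U(a)$ times $\prod_{\nu\notin E}(1+U(a_{j,\nu}))$. So, by (\ref{beta}) and (F1), the class of $\varphi(\beta)$ in $\Lambda^dT$ is
$$e=\sum_je_j,\qquad e_j=\sum_{E\in\mathcal H_j}\ \bigwedge_{\nu\notin E}\dlog\varphi(a_{j,\nu}).$$

\begin{prop}\label{recover}
Let $\sigma$ be an automorphism of $\Bbbk$. If some $\sigma$-semilinear automorphism of $T$ fixes $e$, then $\sigma$ fixes $\varphi(x)$ and $\varphi(y)$, for the coordinates $x,y$ on any factor $C$ of $A$. The same holds with $\varphi$ the identity and $\Bbbk$ an algebraic closure of $\kappa$.
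\end{prop}
\begin{proof}
Denote the semilinear map also by $\sigma$. The space $T$ is the direct sum of one subspace of dimension $r$ for each node. Let $T_j$ be the sum over the nodes of $j$. It has the basis $\dlog\varphi(a_{j,\nu})$, and we denote the dual basis by $X_\nu$. Under the isomorphism $\Lambda^dT_j\cong\Lambda^cT_j^*\otimes\det T_j$, the element $e_j$ corresponds to $F_j$, and contraction corresponds to multiplication.

Let $b=r+2$. The spaces $\Lambda^{d-b}T_j$ are independent, because $d-b>r$. So, an element of $\Lambda^bT^*$ kills $e$ if and only if it kills every $e_j$. Since $b<c$, Lemma \ref{ann} shows that this happens if and only if it restricts to zero on every $T_j$. Dually, the contractions of $e$ that lie in degree $b$ span $\sum_j\Lambda^bT_j$. By Lemma \ref{recognize}, $\sigma$ permutes the $T_j$, and hence the $e_j$.

Now, let $b=\lfloor c/2\rfloor$. By (H1), a set of $c-b$ vertices lies in at most one edge. So, the contractions of $F_j$ that lie in degree $b$ span $\sum_E\Lambda^b\la X_\nu:\nu\in E\ra$. By Lemma \ref{recognize}, $e_j$ determines the subspaces $\la X_\nu:\nu\in E\ra$ of $T_j^*$. Their number determines $j$, so $\sigma$ preserves each $T_j$. By (H2), the lines $\Bbbk X_\nu$ are exactly the one-dimensional intersections of two of these subspaces. By (H3), $\sigma$ preserves each of these lines. Dually, it preserves each line $\Bbbk\dlog\varphi(a_{j,\nu})$.

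Thus, $\sigma$ preserves the line spanned by $\dlog\varphi(u)$, for every letter $u$ on every factor $Z$ of $A$. For $u=x$ or $u=y$, the letters $x'$, $u$, $x'u$ and $x'(1-u)$ give four lines in a plane, spanned by vectors of the form
$$\omega',\qquad\omega,\qquad\omega'+\omega,\qquad\omega'+\varphi\Big(\frac u{1+u}\Big)\omega.$$
Their cross-ratio is fixed by $\sigma$, hence so is $\varphi(u)$. The same applies to $x'$ and $y'$.
\end{proof}

\begin{thm}\label{isolated}
The element $\beta$ is isolated.
\end{thm}
\begin{proof}
Let $\beta_t=\sum U(f_\nu)\in\m^d\mathcal R(t)$ have value $\beta$ at $0$. Since $U(t)=1$, we may assume that the $f_\nu$ are units at $0$. By Proposition \ref{formal}, $\beta_t=U(\lambda)\varphi(\beta)$.

The class of $\beta_t$ in $\Lambda^dT$ is $e$, because $U(\lambda)$ is $1$ modulo $\m$. So, $e$ is defined over $\kappa(t)$. By Proposition \ref{recover}, for each factor $C$ of $A$, the point $(\varphi x,\varphi y)$ of $C$ is fixed by all the automorphisms of $\Bbbk$ over $\kappa(t)$. Hence, its image under a power of Frobenius lies in $C(\kappa(t))$. Since $C$ has genus one, $C(\kappa(t))=C(\kappa)$. It follows that the power series $\varphi x$ and $\varphi y$ are constant. So, $\varphi$ is the identity on $k_0(A)$, and then on $\kappa$ by separability.

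We obtain $(\lambda\otimes1)\beta=(1\otimes\lambda)\beta_t$. This is a system of linear equations over $L(t)$ for the coordinates of $\lambda$ in a basis of $\kappa$ over $L$. It has a non-zero solution over $L((t))$, and therefore one over $L(t)$. So, we can take $\lambda\in\kappa(t)^\times$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{intro}]
The form $q$ lies in $I^d_n(k(A))$ by Proposition \ref{inId}.

1) Let $q'$ be $R$-equivalent to $q_K$. By Theorem \ref{isolated} and Proposition \ref{reduction}, we have $\beta(q')\in U(\kappa^\times)\beta$, so the tensor $\beta(q')$ has rank $n$. Hence, $q'$ is not Witt equivalent to a form of smaller dimension.

2) Suppose that $q_K$ is the fiber of a rational family at a $K$-point $P$. After shrinking the base around the image of $P$, the family is diagonal. Let $P_0$ be a $k$-point of the base, and restrict the family to the line $P+t(P_0-P)$. The resulting form over $K(t)$ lies in $I^d$. Indeed, it is obtained from the generic fiber by the specialization homomorphisms of Witt rings attached to a regular system of parameters, and these preserve $I^d$. After clearing denominators, it links $q_K$ to the fiber at $P_0$. This fiber is hyperbolic, since $k$ is algebraically closed, which contradicts 1).

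3) Take $K=k(A)$. The translation by $P\in A(k)$ preserves the valuation, and induces on $\kappa=k_0(A)$ the translation $\sigma$ by the reduction $\bar P$. Suppose that the translate of $q$ is $R$-equivalent to $q$. Then, $\sigma(\beta)\in U(\kappa^\times)\beta$, so $\sigma$ fixes the class of $\beta$ in $\Lambda^d\Omega$. Extend $\sigma$ to an algebraic closure of $\kappa$. By Proposition \ref{recover}, $\sigma$ fixes all the coordinates of $A$, so $\bar P=0$. Hence, points with different reductions give inequivalent translates of $q$. The reduction map $A(k)\to A(k_0)$ is surjective and $A(k_0)$ is infinite, which completes the proof.
\end{proof}

\begin{cor}\label{groups}
Let $d$ and $n$ be as in Theorem \ref{intro}.

1) There is a regular local $k$-algebra $\mathcal O$ with residue field $k(A)$ such that $q$ does not lift to a form of rank $n$ over $\mathcal O$ whose generic fiber lies in $I^d$.

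2) Let $G\to O_n$ be a homomorphism of linear algebraic groups over $k$ such that the image of $H^1(K,G)\to H^1(K,O_n)$ is $I^d_n(K)$ for all fields $K\supset k$. Then, the classifying space of $G$ is not retract rational.
\end{cor}
\begin{proof}
For 1), let $\mathcal O$ be the local ring of an affine space at the generic point of a subvariety birational to $A$. A lift would spread out to a rational family having $q$ as a member.

For 2), let $X$ be the base of the versal $G$-torsor given by a generically free representation. Every $G$-torsor over a field containing $k$ is the fiber at a point of any prescribed dense open subset of $X$. If $X$ were retract rational, the identity of some dense open subset would factor through an open subset of an affine space. Pulling back the associated quadratic form would give a rational family containing all the forms in $I^d_n$, and in particular $q$.
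\end{proof}

{\footnotesize
\begin{thebibliography}{00}

\bibitem{B} S. D. Berman, \textit{On the theory of group codes}, Cybernetics 3 (1967), 25-31.

\bibitem{BT} F. Bogomolov, Yu. Tschinkel, \textit{Milnor $K_2$ and field homomorphisms}, Surveys in Differential Geometry XIII, International Press, 2009, 223-244.

\bibitem{BRV} P. Brosnan, Z. Reichstein, A. Vistoli, \textit{Essential dimension, spinor groups, and quadratic forms}, Ann. of Math. 171 (2010), 533-544.

\bibitem{CM} V. Chernousov, A. Merkurjev, \textit{Essential dimension of spinor and Clifford groups}, Algebra Number Theory 8 (2014), 457-472.

\bibitem{EV} B. Erol, D. Valloni, \textit{Unramified differential forms and the Noether problem in positive characteristic}, arXiv:2612.37591.

\bibitem{HOR} N. Huang, D. Ofek, Z. Reichstein, \textit{Quadratic forms and Reed--Muller codes}, arXiv:2611.39314.

\bibitem{Ka} K. Kato, \textit{Symmetric bilinear forms, quadratic forms and Milnor K-theory in characteristic two}, Invent. Math. 66 (1982), 493-510.

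\bibitem{Kn} M. Knebusch, \textit{Specialization of quadratic and symmetric bilinear forms, and a norm theorem}, Acta Arith. 24 (1973), 279-299.

\bibitem{Ko} J. Koll\'ar, \textit{Nonrational hypersurfaces}, J. Amer. Math. Soc. 8 (1995), 241-249.

\bibitem{M1} A. Merkurjev, \textit{Invariants of algebraic groups and retract rationality of classifying spaces}, Proc. Sympos. Pure Math. 94, Amer. Math. Soc., 2017, 277-294.

\bibitem{M2} A. Merkurjev, \textit{Rationality problem for classifying spaces of spinor groups}, Proc. Steklov Inst. Math. 307 (2019), 115-124.

\bibitem{Mi} J. Milnor, \textit{Symmetric inner products in characteristic 2}, Prospects in Mathematics, Ann. of Math. Studies 70, 1971, 59-75.

\bibitem{Mn} N. Mn\"ev, \textit{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346, Springer, 1988, 527-543.

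\bibitem{PST} R. Parimala, V. Suresh, J.-P. Tignol, \textit{On the Pfister number of quadratic forms}, arXiv:0808.3840.

\bibitem{P} A. Pfister, \textit{Quadratische Formen in beliebigen K\"orpern}, Invent. Math. 1 (1966), 116-132.

\bibitem{R} M. Rost, \textit{On the Galois cohomology of Spin(14)}, notes, 1999, revised 2006.

\bibitem{SV} A. Smirnov, A. Vishik, \textit{Subtle characteristic classes}, arXiv:1401.6661.

\bibitem{T} F. Tanania, \textit{Motivic cohomology of the Nisnevich classifying space of even Clifford groups}, arXiv preprint, 2023.

\end{thebibliography}
}

\end{document}
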